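# Nonlinear Chung–Diaconis–Graham chains mix in time $p^{o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a rational function of degree $d\ge2$ that permutes $\mathbb F_p$. We prove that the chain $X_{n+1}=f(X_n)+\varepsilon_{n+1}$ mixes in $\exp(O(\sqrt{\log p\log d}))$ steps, for every prime $p>d$ and every starting point, even when the noise takes only two values. The same holds for the square-and-add chain when $p\equiv3\pmod 4$. The best previous bounds were $p^{1+o(1)}$. For noise uniform on an arbitrary set of size $\exp(\omega(\sqrt{\log p}))$, and any $f$ of fixed degree at least two, we prove cutoff at the entropic time from almost every starting point. The proof combines an interpolation determinant with a new zero estimate in characteristic $p$.

## 1. Introduction

Let $p$ be prime and let $f\in\mathbb F_p(X)$ have degree $d$. We regard $f$ as a map $\mathbb F_p\to\mathbb F_p$ by assigning arbitrary values at its poles. Consider the chain
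$$X_{n+1}=f(X_n)+\varepsilon_{n+1},$$
where the $\varepsilon_n$ are independent with law $\mu$. Write $K_\mu$ for its transition matrix, and $K_S$ when $\mu$ is uniform on $S\subseteq\mathbb F_p$.

### Previous results

For $f(x)=2x$ this is the process of Chung, Diaconis and Graham [CDG]. Eberhard and Varjú [EV] proved that it has cutoff for almost all odd moduli. Chatterjee and Diaconis [CD] showed that a random permutation $f$ gives mixing time $O(\log p)$, and asked for explicit examples. He, Pham and Xu [HPX] proved that $f(x)=1/x$ gives order $\log p$, using expansion in $\mathrm{SL}_2(\mathbb F_p)$ [BG].

These algebraic examples have degree one, so their steps lie in a fixed algebraic group. For $d\ge2$ there is no such group, and much less was known for noise of bounded support.

- He [He] proved the bound $O(p^{1+\epsilon})$ for permutations of bounded degree, such as $x^3$ with $p\equiv2\pmod3$. This holds for the lazy chain, and for the non-lazy chain under assumptions on $\mu$.
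- The square-and-add chain $X_n^2\pm1$ is discussed in [DHI]. For its lazy version with $p\equiv3\pmod4$, He obtained the same bound, and Shkredov [Sh] improved it to $O(p\log p)$.

The lower bound is of order $\log p$, and the gap is highlighted in [He, HPX, Sh]. To my knowledge, no bound $o(p)$ was known for any fixed $f$ of degree at least two.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $\mu$ give mass at least $\alpha>0$ to each of two distinct points of $\mathbb F_p$. Suppose that either

- (a) $2\le d<p$ and $f$ permutes $\mathbb F_p$; or
- (b) $f(x)=x^2$, $p\equiv3\pmod4$, and $\mu$ is symmetric.

Then the chain has a unique stationary law $\pi$, and for all $a\in\mathbb F_p$ and $n\ge1$,
$$\|K_\mu^n(a,\cdot)-\pi\|_{TV}\le\sqrt p\,\exp\!\big(-\alpha n\,e^{-C\sqrt{\log p\log d}}\big).$$
In particular, the mixing time is at most $\alpha^{-1}\exp(O(\sqrt{\log p\log d}))$.

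For fixed $\alpha$ this is $p^{o(1)}$ whenever $d=p^{o(1)}$, uniformly in the coefficients of $f$. Theorem 1 follows from an equidistribution theorem in which $f$ need not be a permutation and $S$ is arbitrary.

**Theorem 2.** Let $d\ge2$. Let $k\ge2$ and $\Lambda\ge\max\{(4d)^k,\log p\}$ be integers. If $S\subseteq\mathbb F_p$ and $|S|\ge\Lambda^{60}p^{1/k}$, then
$$\sum_{a,b\in\mathbb F_p}\Big(K_S^k(a,b)-\frac1p\Big)^2\le\frac{14}{\Lambda}.$$

The exponent $1/k$ is optimal, since $k$ steps reach at most $|S|^k$ points.

**Corollary 3 (cutoff).** Fix $d\ge2$ and let $p\to\infty$, with $f$ and $S$ depending on $p$ and $\log|S|/\sqrt{\log p}\to\infty$. For large $p$ the stationary law of $K_S$ is unique, and it is within $o(1)$ of uniform. Put $t=\log p/\log|S|$ and fix $\epsilon\in(0,1)$. The total variation distance to stationarity is $1-o(1)$ at time $\lfloor(1-\epsilon)t\rfloor$ from every starting point. It is $o(1)$ at time $\lceil(1+\epsilon)t\rceil$ from all but $o(p)$ starting points.

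**Corollary 4 (expansion).** There is an absolute constant $C$ such that, if $2\le d<p$ and $A\subseteq\mathbb F_p$ has $|A|\le p/2$, then
$$|(A+1)\setminus A|+|f(A)\setminus A|\ge|A|\,e^{-C\sqrt{\log p\log d}}.$$

We do not reach the bound $O(\log p)$ suggested in [Sh]. Our method needs both $|S|\ge d^k$ and $|S|^k\ge p$, which accounts for the square root in Theorem 1.

### Method

A noise sequence of length $k$ determines a rational function of degree $d^k$. If the graphs of many such functions concentrate on a set of points, an interpolation determinant has too many zeros and must vanish. This produces a polynomial relation satisfied by all these noise sequences. The main work is a zero estimate showing that such a relation has few solutions.

The determinant is in the style of Bombieri and Pila [BP]. Using auxiliary variables to force high-order vanishing is also central to the Szemerédi–Trotter theorem of Lewko [Le] (see also Miao and Xie [MX]) and to the list-decoding theorem of [BCPZZ]. Here both the degree of the curves and the number of parameters grow with $p$. Moreover, to get the exact main term we must allow relations of degree up to $p-1$, which brings in inseparability.

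## 2. The iterates and the zero estimate

Throughout Sections 2–4 we assume the hypotheses of Theorem 2, and put
$$L=|S|,\qquad D=d^k,\qquad \ell=\Lambda^5,\qquad m=\Lambda^7.$$
Thus $64\le4^kD\le\Lambda<p$.

For $\mathbf h=(h_1,\dots,h_k)$, write $\mathbf h'=(h_1,\dots,h_{k-1})$ and define
$$w_0(X)=X,\qquad w_i=f(w_{i-1})+h_i,\qquad w_{\mathbf h}=w_k.$$
Represent $f$ by coprime binary forms $F_1,F_2$ of degree $d$. Starting from $(P_0,Q_0)=(X,1)$, set $Q_i=F_2(P_{i-1},Q_{i-1})$ and $P_i=F_1(P_{i-1},Q_{i-1})+h_iQ_i$. Then
$$w_{\mathbf h}=\frac PQ=h_k+z,\qquad z=\frac NQ,\qquad P=N+h_kQ,$$
where $N,Q\in\mathbb F_p[X,\mathbf h']$ have degree at most $D$ in $X$ and total degree at most $D$ in $\mathbf h'$. For $\mathbf h$ with coordinates in any extension of $\mathbb F_p$, the function $w_{\mathbf h}$ has degree exactly $D$. Since $D<p$, it is separable.

**Lemma 5.** There is $c_0\in\overline{\mathbb F}_p$ such that, for every such $\mathbf h$ and every $i<k$,
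$$h_i=c_0-f(w_{i-1}(\xi_i))\tag{1}$$
for some ramification point $\xi_i$ of $w_{\mathbf h}$. Consequently the map $\mathbf h\mapsto w_{\mathbf h}$ is at most $(2D)^k$-to-one.

*Proof.* Since $2\le d<p$, Riemann–Hurwitz shows that $f$ has at least two ramification points. Let $c_0$ be a finite one. Choose $\xi_i$ on the projective line over an algebraic closure with $w_i(\xi_i)=c_0$. Then $w_{i+1}$, and hence $w_k$, is ramified at $\xi_i$, and (1) holds.

The function $w_{\mathbf h}$ has at most $2D$ ramification points. So, given $w_{\mathbf h}$ and $h_1,\dots,h_{i-1}$, there are at most $2D$ choices for $h_i$ when $i<k$, and at most one when $i=k$. ∎

Let $x$ be an indeterminate, $\mathbb K=\mathbb F_p(x)$, and $R=\mathbb K[h_1,\dots,h_{k-1},y]$. We call
$$(\mathbf h',w_{\mathbf h}(x))\in\mathbb K^k,\qquad\mathbf h\in S^k,$$
the *grid points*. There are $L^k$ of them.

**Proposition 6 (zero estimate).** A nonzero $\Phi\in R$ with $\deg_{\mathbf h'}\Phi\le m$ and $\deg_y\Phi<p$ vanishes at no more than $\Lambda^{-5}L^k$ grid points.

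We prove this in Section 4.

## 3. Proof of Theorem 2

Fix $\mathcal A\subseteq\mathbb F_p^2$ of size $n\ge1$. For $\mathbf h\in S^k$, let $I(\mathbf h)$ count the pairs $(a,b)\in\mathcal A$ with $Q(a,\mathbf h')\ne0$ and $w_{\mathbf h}(a)=b$.

**Lemma 7.** Let $H\subseteq S^k$ and $J\ge1$. Suppose that no nonzero $\Phi\in R$ with $\deg_{\mathbf h'}\Phi\le m$ and $\deg_y\Phi<J$ vanishes at all grid points indexed by $H$. Then some $\mathbf h\in H$ satisfies
$$I(\mathbf h)\le(1+\Lambda^{-1})\frac nJ+\frac{DJ}{\ell}.\tag{2}$$

*Proof.* Put $\rho=\binom{m+k-1}{k-1}$ and $\rho'=\binom{m+2\ell D+k-1}{k-1}$. Then
$$\rho'/\rho\le(1+2\ell D/m)^k\le1+\Lambda^{-1}.$$

Consider the matrix with rows indexed by $\mathbf h\in H$ and entries $(\mathbf h')^\beta w_{\mathbf h}(x)^j$, where $|\beta|\le m$ and $0\le j<J$. By hypothesis it has full column rank $\rho J$. Choose a set $H_0$ of $\rho J$ rows with nonzero determinant, and multiply row $\mathbf h$ by $Q(x,\mathbf h')^{J-1}$. The determinant becomes a nonzero polynomial $\Theta\in\mathbb F_p[x]$ of degree at most $\rho DJ^2$.

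For $(a,b)\in\mathcal A$, let $H_{a,b}$ be the set of $\mathbf h\in H_0$ with $Q(a,\mathbf h')\ne0$ and $w_{\mathbf h}(a)=b$. The multipliers of these rows are units at $x=a$, so we may remove them when computing $\operatorname{ord}_a\Theta$. Put $u=x-a$. For $\mathbf h\in H_{a,b}$,
$$w_{\mathbf h}(a+u)=b+z(a+u,\mathbf h')-z(a,\mathbf h')=\sum_{i\ge0}\frac{c_i(\mathbf h')}{Q(a,\mathbf h')^{2i}}\,u^i,$$
where $c_i$ is a polynomial of degree at most $2iD$ that depends only on $i,a,b$. Every power of this series has the same form.

Modulo $u^\ell$, row $\mathbf h$ is therefore $Q(a,\mathbf h')^{-2\ell}$ times the value at $\mathbf h'$ of a fixed vector-valued polynomial of degree at most $m+2\ell D$. So the rows in $H_{a,b}$ span an $\mathbb F_p$-space of dimension at most $\rho'$ modulo $u^\ell$. Row operations make at least $|H_{a,b}|-\rho'$ of them divisible by $u^\ell$.

For fixed $a$, the sets $H_{a,b}$ are disjoint. Summing orders of vanishing over $a$ gives
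$$\ell\Big(\sum_{\mathbf h\in H_0}I(\mathbf h)-\rho'n\Big)\le\deg\Theta\le\rho DJ^2.$$
Divide by $\ell\rho J$. ∎

Take $J=\min\{p,\lceil\Lambda^2\sqrt n\rceil\}$. The right side of (2) is then at most $(1+\Lambda^{-1})n/p+3\Lambda^{-2}\sqrt n$.

Let $H$ be the set of $\mathbf h\in S^k$ for which (2) fails. By Lemma 7 and Proposition 6, $|H|\le\Lambda^{-5}L^k$. Two distinct functions $w_{\mathbf h}$ agree at no more than $2D$ points. Cauchy–Schwarz and Lemma 5 therefore give
$$\sum_{\mathbf h\in H}I(\mathbf h)\le\sqrt n\,\big(2D|H|^2+p(2D)^k|H|\big)^{1/2}\le\Lambda^{-2}\sqrt n\,L^k,$$
where we used $p(2D)^k\le\Lambda^{-5}L^k$.

Now run the chain from $a$ with noise $\mathbf h$. If none of $X_0,\dots,X_{k-1}$ is a pole of $f$, then $Q(a,\mathbf h')\ne0$ and $X_k=w_{\mathbf h}(a)$. For fixed $\mathbf h'$, at most $d+\dots+d^k\le2D$ starting points meet a pole before time $k$. Averaging over $h_k$, these trajectories contribute at most $2D\min\{1,n/L\}\le\Lambda^{-2}\sqrt n$ to $\sum_{\mathcal A}K_S^k(a,b)$.

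Adding the contributions and using $n\le p^2$, we obtain, for every $\mathcal A$,
$$\sum_{(a,b)\in\mathcal A}\Big(K_S^k(a,b)-\frac1p\Big)\le\frac{2\sqrt{|\mathcal A|}}{\Lambda}.\tag{3}$$

Put $\mathcal E(a,b)=K_S^k(a,b)-1/p$. By (3), the $n$th largest entry of $\mathcal E$ is at most $2/(\Lambda\sqrt n)$. Hence the squares of the positive entries sum to at most $4(1+2\log p)/\Lambda^2\le12/\Lambda$.

The entries of $\mathcal E$ sum to zero, so by (3) the negative entries have total absolute value at most $2p/\Lambda$. Each has absolute value at most $1/p$, so their squares sum to at most $2/\Lambda$. This proves Theorem 2. ∎

## 4. Proof of the zero estimate

Every grid point is invariant under a natural derivation. We bound the number and degrees of the maximal invariant subvarieties of $\{\Phi=0\}$. We then show that each contains few grid points.

### 4.1. Degrees and invariant subvarieties

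Substitute $X=x$ to regard $N,Q$ as elements of $R$. A *subvariety* means an integral closed $\mathbb K$-subscheme of $U=\operatorname{Spec}R[1/Q]$. It need not be geometrically reduced. Write $I(Z)\subset R$ for the prime ideal of $Z$, and $\mathcal N(Z)$ for the number of grid points on $Z$. All grid points lie in $U$, and $h_k=y-z$ is a regular function on $U$.

The *size* of $G\in R$ is $\max\{\deg_{\mathbf h'}G,\ p^{-1}\deg_yG\}$. For an ideal $I$, let $I_{\le s}$ be the $\mathbb K$-space of its elements of size at most $s$.

Let $\deg Z$ be the degree of the closure of $Z$ in $\mathbb P^{k-1}\times\mathbb P^1$ with respect to $\mathcal O(1,p)$. Thus $\deg U=kp$. We use Bézout's inequality in the following form, valid over any field [Fu, Ch. 2]. Suppose that $G\notin I(Z)$ has size at most an integer $s$. Then the components $Z'$ of $Z\cap\{G=0\}$ have dimension $\dim Z-1$, and
$$\sum_{Z'}\operatorname{length}\big(\mathcal O_{Z,Z'}/(G)\big)\deg Z'\le s\deg Z.\tag{4}$$

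It follows that
$$\mathcal N(Z)\le L^{\dim Z}\deg Z.\tag{5}$$
This is clear for points, and for *vertical lines* $\{\mathbf h'=\mathbf s\}$ with $\mathbf s\in S^{k-1}$. For any other $Z$ there is $i<k$ such that $h_i-s\notin I(Z)$ for all $s\in S$. Cut by these $L$ hyperplanes and use induction.

Let $\delta$ be the derivation of $R[1/Q]$ with $\delta x=1$ and $\delta h_1=\dots=\delta h_k=0$. In the coordinates $(\mathbf h',y)$,
$$\delta=\partial_x+z_x\partial_y.$$
The derivation $\mathcal D=Q^2\delta$ preserves $R$ and increases size by at most $2D$. Call $Z$ *invariant* if $\mathcal DI(Z)\subseteq I(Z)$. Each grid point is invariant, since it is defined by equations $h_i=s_i$ for $1\le i\le k$, with $s_i\in\mathbb F_p$.

### 4.2. Counting maximal invariant subvarieties

The next lemma lets us pass to radicals at small cost in degree. Its proof adapts the degree bound for test ideals in [BMS].

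**Lemma 8.** Let $\mathfrak a=(G_1,\dots,G_r)\subset R$, where the sizes of the $G_i$ sum to at most $s$. Let $\mathfrak p_1,\dots,\mathfrak p_n$, with $n\ge1$, be distinct primes containing $\mathfrak a$, and put $I=\bigcap\mathfrak p_j$.

- (a) There is $\Psi\notin I$ of size at most $s$ such that $\Psi\sqrt{\mathfrak a}$ lies in the ideal generated by $I_{\le s}$.
- (b) If every $\mathfrak p_j$ is minimal over $\mathfrak a$, some polynomial of size at most $s$ lies in all but exactly one of the $\mathfrak p_j$.

*Proof.* Let $q$ be a large power of $p$. Each $G\in R$ has a unique expansion
$$G=\sum_e\sigma_e(G)^q\,e,\qquad\sigma_e(G)\in R,$$
where $e$ runs over the monomials in $x,\mathbf h',y$ with all exponents less than $q$. The maps $\sigma_e$ are additive, satisfy $\sigma_e(A^qG)=A\sigma_e(G)$, and divide size by at least $q$. Let $\mathfrak b^{[q]}$ be the ideal generated by the $q$th powers of elements of an ideal $\mathfrak b$. Then
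$$G\in\mathfrak b^{[q]}\iff\sigma_e(G)\in\mathfrak b\ \text{ for all }e.\tag{6}$$

Choose a product $G^*=\prod G_i^{a_i}\notin I^{[q]}$ with $\sum a_i$ maximal. This is possible because $1\notin I^{[q]}$ and necessarily $a_i<q$. Then $G^*\mathfrak a\subseteq I^{[q]}$.

Fix generators $t_j$ of $\sqrt{\mathfrak a}$. Multiply $G^*$ by a monomial in the $t_j$ of maximal degree such that the product $G$ stays outside $I^{[q]}$. Some power of $\sqrt{\mathfrak a}$ lies in $\mathfrak a$, so this degree is bounded independently of $q$. Thus
$$G\notin I^{[q]},\qquad G\sqrt{\mathfrak a}\subseteq I^{[q]},\qquad\operatorname{size}(G)\le qs+O(1).$$
Sizes lie in $p^{-1}\mathbb Z$. So for any fixed finite set of polynomials $b$, all $\sigma_e(Gb)$ have size at most $s$ once $q$ is large.

(a) Choose $e_0$ with $\Psi=\sigma_{e_0}(G)\notin I$. Let $\tau$ be the ideal generated by all $\sigma_e(Gt_j)$. These generators lie in $I_{\le s}$. By (6), $Gt_j\in\tau^{[q]}$, and so $Gt_j^q\in\tau^{[q]}$. Hence $\Psi t_j=\sigma_{e_0}(Gt_j^q)\in\tau$.

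(b) Fix $b_j\notin\mathfrak p_j$ lying in every other minimal prime of $\mathfrak a$. If $Ab_j\in\mathfrak p_j^{[q]}$, then $A\in\mathfrak p_j^{[q]}$, by (6) applied to $Ab_j^q$.

By (6) there is $i$ with $G\notin\mathfrak p_i^{[q]}$, and then $Gb_i\notin\mathfrak p_i^{[q]}$. For $j\ne i$ we have $b_ib_j\in\sqrt{\mathfrak a}$, so $Gb_ib_j\in\mathfrak p_j^{[q]}$, and therefore $Gb_i\in\mathfrak p_j^{[q]}$. A suitable $\sigma_e(Gb_i)$ is the required polynomial. ∎

Let $\Phi$ be as in Proposition 6. Call $Z$ *maximal* if it is maximal among the invariant subvarieties contained in $\{\Phi=0\}$. Put $M=4^km$.

The following lemma is a characteristic $p$ relative of Binyamini's Bézout bounds for differential fields [Bi]. The cutting procedure is modelled on [AS].

**Lemma 9.** Any finite set $\mathcal Z$ of maximal subvarieties of codimension $c$ can be ordered as $Z_1,\dots,Z_n$ so that, for each $j$, some polynomial of size at most $M$ vanishes on $Z_{j+1},\dots,Z_n$ but not on $Z_j$. Moreover, $\deg Z_j\le kpM^c$.

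*Proof.* It suffices to find $Z_1$ and then repeat with the remaining members. For $1\le r\le c$ we construct a nonempty set $\mathcal Z_r\subseteq\mathcal Z$ and a polynomial $G_r$ of size at most $2^rm$ such that:

- $G_1,\dots,G_r$ vanish on all members of $\mathcal Z_r$;
- every component of $\{G_1=\dots=G_r=0\}$ containing a member of $\mathcal Z_r$ has codimension $r$.

Start with $\mathcal Z_1=\mathcal Z$ and $G_1=\Phi$. Given stage $r<c$, apply Lemma 8(a) with
$$\mathfrak a=(G_1,\dots,G_r),\qquad I=\bigcap_{Z\in\mathcal Z_r}I(Z),\qquad s=(2^{r+1}-2)m,$$
obtaining $\Psi_r$. Let $\mathcal Z_{r+1}$ consist of those $Z\in\mathcal Z_r$ with $\Psi_r\notin I(Z)$. This set is nonempty.

Let $V$ be a component of $\{G_1=\dots=G_r=0\}$ containing some $Z\in\mathcal Z_{r+1}$. Then $Z\subsetneq V\subseteq\{\Phi=0\}$, so $V$ is not invariant. The ideal $\sqrt{\mathfrak a}$ generates the maximal ideal of $R_{I(V)}$. Hence some $u\in\sqrt{\mathfrak a}$ has $\mathcal Du\notin I(V)$. Since $\Psi_r\notin I(V)$, also $\mathcal D(\Psi_ru)\notin I(V)$.

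Write $\Psi_ru=\sum A_jT_j$ with $T_j\in I_{\le s}$. By the Leibniz rule, some $T_j$ or $\mathcal DT_j$ is not in $I(V)$. All of these lie in $I_{\le2^{r+1}m}$, because $\mathcal DI\subseteq I$ and $D\le m$.

Since $\mathbb K$ is infinite, there is a single $G_{r+1}\in I_{\le2^{r+1}m}$ outside $I(V)$ for each of the finitely many such $V$. By Krull's principal ideal theorem, this completes stage $r+1$.

The members of $\mathcal Z_c$ are components of $\{G_1=\dots=G_c=0\}$. By (4) they have degree at most $kpM^c$. Lemma 8(b) gives $\Psi_c$ vanishing on all of them except one, which we call $Z_1$. The product $\Psi_1\cdots\Psi_c$ vanishes on every member of $\mathcal Z$ except $Z_1$. Its size is at most $2^{c+2}m\le M$. ∎

### 4.3. Invariant hypersurfaces

**Lemma 10.** The invariant components of $\{\Phi=0\}$ contain at most $2mL^{k-1}$ grid points in total.

*Proof.* Let $G$ be an irreducible factor of $\Phi$ defining such a component. Put $m_G=\deg_{\mathbf h'}G$ and $J=\deg_yG<p$. We claim that $J\le m_G$.

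Assume $J\ge1$. Divide $G$ by its leading coefficient in $y$ to get $G_1=\sum g_jy^j$, with $g_j\in\mathbb K(\mathbf h')$ and $g_J=1$. The polynomial $\delta G_1$ is divisible by $G_1$ and has smaller degree in $y$, so it is zero. Thus
$$\partial_xg_j=-(j+1)z_xg_{j+1}\qquad(0\le j<J),\tag{7}$$
and $j+1\ne0$ in $\mathbb F_p$.

Write $z=f(\zeta+h_{k-1})$, where $\zeta=f(w_{k-2}(x))$. Then $z_x=f'(\zeta+h_{k-1})\zeta_x$ and $\zeta_x\ne0$. View all these as rational functions of $h_{k-1}$ over $\overline{\mathbb F}_p(x,h_1,\dots,h_{k-2})$.

- If $f$ is a polynomial, take orders at $h_{k-1}=\infty$. Then $\operatorname{ord}z_x\le-1$, and $\partial_x$ does not decrease order.
- If $f$ has a finite pole $\beta$, take orders at $h_{k-1}=\beta-\zeta$. Then $\operatorname{ord}z_x\le-2$, since $d<p$, and $\partial_x$ decreases order by at most one.

In either case (7) gives $\operatorname{ord}g_j\le\operatorname{ord}g_{j+1}-1$. So $g_0$ has a pole of order at least $J$. It is a quotient of polynomials of degree at most $m_G$, which proves the claim.

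By Schwartz–Zippel, the leading coefficient of $G$ vanishes at no more than $m_GL^{k-2}$ points of $S^{k-1}$. Above every other point, $G$ has at most $J$ zeros. Hence $G$ vanishes at no more than $2m_GL^{k-1}$ grid points. Finally, $\sum_Gm_G\le m$. ∎

### 4.4. Invariant curves

For an invariant curve we can replace the degree in (5) by the degree divided by $p$, at the cost of squaring the bound.

**Lemma 11.** An invariant curve $\Gamma$ of degree $g$ satisfies $\mathcal N(\Gamma)\le\Lambda^6L^2(g/p)^2$.

*Proof.* **Step 1: heights.** Let $E=\mathbb K(\Gamma)$, $\mathbb K_0=\mathbb F_p(x^p)$, and $F=\mathbb K_0(h_1,\dots,h_k)\subseteq E$. Then $E=F(x)$. By invariance, $\delta$ induces a derivation of $E$. It kills $F$ but not $x$, so $E/F$ is purely inseparable of degree $p$.

For each place $v$ of $F/\mathbb K_0$, let $\mathcal O_v\subset F$ be its valuation ring, $\kappa_v$ its residue field, and $q_v=[\kappa_v:\mathbb K_0]$. Normalise $v$ so that a uniformiser has value $q_v$, and extend it uniquely to $E$. The ramification index and residue degree of this extension have product $p=[\mathbb K:\mathbb K_0]$. So these extensions are the places of $E/\mathbb K$, each normalised by its degree over $\mathbb K$.

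Use the standard height
$$\operatorname{ht}(\phi_0:\dots:\phi_r)=-\sum_v\min_iv(\phi_i),\qquad\operatorname{ht}\phi=\operatorname{ht}(1:\phi),$$
extended as an absolute height to $\overline E$, with $\operatorname{ht}\infty=0$. It satisfies $\operatorname{ht}(\phi+\psi)\le\operatorname{ht}\phi+\operatorname{ht}\psi$ and $\operatorname{ht}f(\phi)\le d\operatorname{ht}\phi$. By Gauss's lemma, a root of a nonzero polynomial has height at most that of its coefficient vector.

Put $\Delta=\operatorname{ht}(1:h_1:\dots:h_{k-1})$ and $Y=\operatorname{ht}y$, so that $g=\Delta+pY$. Let $W$ be the height of the joint coefficient vector of $P,Q\in F[X]$. Since $h_k=y-z$, we have $\operatorname{ht}h_k\le Y+D\Delta$. Therefore
$$W\le2Dg,\qquad\operatorname{ht}(1:h_1:\dots:h_k)\le2Dg.\tag{8}$$

Each ramification point $\xi$ of $w_{\mathbf h}$ is $\infty$ or a root of $P'Q-PQ'\ne0$, so $\operatorname{ht}\xi\le2W$. Induction using (1) shows that, for $i<k$ and all such $\xi$,
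$$\operatorname{ht}h_i\le(2d)^iW,\qquad\operatorname{ht}w_i(\xi)\le2(2d)^iW.$$
Summing over $i$ gives
$$\Delta\le\Lambda W.\tag{9}$$

**Step 2: the case $W\le2Y$.** By (9) and $g>0$, the integer $Y$ is positive, so $g\ge p$. A vertical line contains $L$ grid points. Otherwise there is $i<k$ such that $h_i-s\ne0$ in $E$ for all $s\in S$. Each of these functions has at most $\operatorname{ht}h_i\le\Delta\le2\Lambda g/p$ zeros. In both cases $\mathcal N(\Gamma)\le2\Lambda Lg/p$, which suffices.

From now on assume $W>2Y$.

**Step 3: a place where $x$ is close to $F$.** At each $v$, scale $(P,Q)$ by an element of $F^\times$ to get a pair $(P_v,Q_v)$ over $\mathcal O_v$ with some coefficient a unit. Put
$$\gamma_v=\min\{v(P_v(x)),v(Q_v(x))\}\ge0.$$
Since $y=P(x)/Q(x)$, we have $\sum_v\gamma_v=W-Y>W/2$.

The resultant of $P,Q$, regarded as binary forms of degree $D$, is nonzero and is homogeneous of degree $2D$ in their coefficients. By the product formula,
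$$\sum_vv(\operatorname{Res}(P_v,Q_v))=2DW.$$
Each term is nonnegative. If $\gamma_v>0$, the reductions of $P_v,Q_v$ have a common root, so the term is at least $q_v$. Hence $\sum_{\gamma_v>0}q_v\le2DW$. We can therefore fix a place $v$ such that, with $q=q_v$,
$$\gamma_v\ge\frac q{4D},\qquad q\le2DW\le4D^2g.\tag{10}$$

Let $T$ be one of $P_v,Q_v$ that has a unit coefficient. The residue of $x$ is a root of the reduction of $T$, so it has degree at most $D<p$ over $\kappa_v$. It is also purely inseparable over $\kappa_v$, so it lies in $\kappa_v$. Choose $u\in\mathcal O_v$ with $v(x-u)>0$. We claim that
$$v(x-u)\ge\frac q{4D^2}.\tag{11}$$

Expand $T(X)=\sum T_i(X-u)^i$, and let $i_0\le D$ be the first index for which $T_i$ is a unit. Suppose that (11) fails, and put $X=x$. The term with index $i_0$ has valuation less than $q/(4D)$. Earlier terms have valuation at least $q$, and later terms have valuation larger than that of term $i_0$. So $v(T(x))<q/(4D)$, contradicting (10).

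**Step 4: counting functions on $\Gamma$.** Let $t$ be a uniformiser of $\mathcal O_v$, and put
$$B=\mathcal O_v[x]\subset E,\qquad\mathfrak n=(t,x-u)B.$$
The ring $B$ contains $\mathbb K$, and $B/\mathfrak n\cong\kappa_v$ has dimension $q/p$ over $\mathbb K$. In particular $q\ge p$. Since $\mathfrak n$ has two generators,
$$\dim_{\mathbb K}B/\mathfrak n^r\le r^2q/p\qquad(r\ge1).$$
By (11), every element of $\mathfrak n^r$ has valuation at least $rq/(4D^2)$.

Let $s=kL$, and let $\mathcal V\subset E$ be the $\mathbb K$-span of the monomials of degree at most $s$ in $h_1,\dots,h_k$. Such polynomials interpolate every function on $S^k$, so $\mathcal N(\Gamma)\le\dim\mathcal V$.

Choose $\lambda\in\{1,h_1,\dots,h_k\}$ with $v(\lambda)$ minimal. Then $\lambda^{-s}\mathcal V\subseteq B$. For $0\ne\phi\in\mathcal V$, the product formula and (8) give
$$v(\lambda^{-s}\phi)\le s\operatorname{ht}(1:h_1:\dots:h_k)\le2Dgs.$$
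Thus $\lambda^{-s}\mathcal V$ injects into $B/\mathfrak n^r$ for $r=\lfloor8D^3gs/q\rfloor+1$. By (10), $r\le16D^3gs/q$. Since $q\ge p$,
$$\mathcal N(\Gamma)\le\frac{256D^6g^2s^2}{pq}\le256k^2D^6L^2(g/p)^2\le\Lambda^6L^2(g/p)^2.\qquad∎$$

**Lemma 12.** Let $Z$ be invariant of dimension $e\ge1$, and let $\deg Z\le p\theta$ with $\theta\ge1$. Then
$$\mathcal N(Z)\le\Lambda^6\theta L^{e+1}\frac{\deg Z}p.$$

*Proof.* We use induction on $e$. The case $e=1$ is Lemma 11. For $e\ge2$, choose $i<k$ with $h_i$ nonconstant on $Z$. Let $Z'$ be a component of $Z\cap\{h_i=s\}$, with $s\in S$, and let $\nu$ be the length of $A=\mathcal O_{Z,Z'}/(h_i-s)$. By (4), $\deg Z'\le p\theta$.

If $\nu<p$, then $Z'$ is invariant, by the following argument of Seidenberg [Se]. The derivation $\delta$ acts on $A$. Let $u$ lie in the maximal ideal, and let $r\le\nu$ be least with $u^r=0$. Then $ru^{r-1}\delta u=0$, so $\delta u$ is not a unit. Hence the induction hypothesis applies to $Z'$.

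If $\nu\ge p$, use (5) instead. In both cases
$$\mathcal N(Z')\le\Lambda^6\theta L^e\,\frac{\nu\deg Z'}p.$$
Sum over $Z'$ using (4), and then over $s\in S$. ∎

### 4.5. Proof of Proposition 6

Each grid point on $\{\Phi=0\}$ is invariant, so it lies in a maximal subvariety. Choose one for each such point. We divide the chosen subvarieties into three classes, noting that $2kM\le DM\le\Lambda^8$.

**Codimension one.** By Lemma 10, these contain at most $2mL^{k-1}\le2\Lambda^{-53}L^k$ grid points.

**Codimension $c\ge2$, with $y$ algebraic over $\mathbb K$ on $Z$.** This class includes the case where $Z$ is a point. The polynomials in Lemma 9 are linearly independent. So for each $c$ there are at most $\dim R_{\le M}\le p(2M)^k$ such subvarieties.

Since $Z$ has a $\mathbb K$-point, $y$ equals an element of $\mathbb K$ on $Z$. By Lemma 5, $\mathcal N(Z)\le(2D)^k$. This class therefore contains at most
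$$kp(4MD)^k\le p\Lambda^{9k}\le\Lambda^{-102}L^k$$
grid points.

**Codimension $c\ge2$, with $y$ transcendental over $\mathbb K$ on $Z$.** Put $e=k-c\ge1$. Order these subvarieties as $Z_1,\dots,Z_n$ by Lemma 9, with corresponding polynomials $\Psi_1,\dots,\Psi_n$.

On $Z_j$, the function $y$ and some $e-1$ of $h_1,\dots,h_{k-1}$ are algebraically independent. Let $\mathcal V_j$ be the space of polynomials of size at most $s=kM$ in these variables. Restricting successively to $Z_n,Z_{n-1},\dots$ shows that the sum $\sum_j\Psi_j\mathcal V_j\subseteq R_{\le s+M}$ is direct. Hence
$$n\le\frac{(p(s+M)+1)\binom{s+M+k-1}{k-1}}{(ps+1)\binom{s+e-1}{e-1}}\le\Big(1+\frac1k\Big)^e(s+M+1)^c\le3\Lambda^{8c}.$$

By Lemma 9, Lemma 12 applies with $\theta=\Lambda^{8c}$. It gives $\mathcal N(Z_j)\le\Lambda^{6+16c}L^{k-c+1}$. Since $L\ge\Lambda^{60}$, this class contains at most
$$\sum_{c\ge2}3\Lambda^{6+24c}L^{k-c+1}\le6\Lambda^{-6}L^k$$
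grid points.

As $\Lambda\ge64$, the three bounds sum to at most $\Lambda^{-5}L^k$. ∎

## 5. Mixing, cutoff and expansion

Norms without subscripts are $\ell^2$ norms for counting measure. Under the hypotheses of Theorem 2, every row vector $\nu$ with sum zero satisfies
$$\|\nu K_S^k\|=\|\nu\mathcal E\|\le\sqrt{14/\Lambda}\,\|\nu\|\le\tfrac12\|\nu\|.\tag{12}$$

For Theorem 1 and Corollary 4 we choose
$$k=\Big\lceil\sqrt{\log p/\log d}\,\Big\rceil,\qquad\Lambda=\max\{(4d)^k,\lceil\log p\rceil\},\qquad L=2\lceil\Lambda^{60}p^{1/k}\rceil.\tag{13}$$
Then $k\ge2$ and $\log L=O(\sqrt{\log p\log d})$.

### Proof of Theorem 1

Let $a_1\ne a_2$ be atoms of $\mu$ of mass at least $\alpha$. In case (b), symmetry lets us take $a_2=-a_1$. Put
$$S=\{a_2+j(a_1-a_2):-L/2<j\le L/2\},$$
and let $\mu_S$ be uniform on $S$. In case (b), $S$ is symmetric.

In case (a), let $\mathcal H$ be the space of real functions on $\mathbb F_p$ with sum zero, and let $\Pi=f_*$ be push-forward by $f$.

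In case (b), let $\mathcal H$ be the space of even functions with sum zero, and let $\Pi\nu$ be the even part of $f_*\nu$. Since $-1$ is not a square, $(\Pi\nu)(\pm a^2)=\nu(a)$.

In both cases $\Pi$ is an isometry of $\mathcal H$. Define contractions of $\mathcal H$ by
$$T\nu=\mu*\Pi\nu,\qquad T_S\nu=\mu_S*\Pi\nu.$$
In case (a), these describe the evolution of signed measures under $K_\mu$ and $K_S$. In case (b), they describe the evolution of the even parts, because $f_*\nu$ depends only on the even part of $\nu$.

If $L<p$, then $|S|=L$ and (12) gives $\|T_S^k\|\le1/2$. If $L\ge p$, then $S=\mathbb F_p$ and $T_S=0$, so the same bound holds.

Let $\nu\in\mathcal H$ have norm one, and put $\eta=1-\|T^k\nu\|^2$. For $0\le i<k$, let $g=\Pi T^i\nu$. Writing $\tau_s$ for translation by $s$, we have
$$\sum_s\mu(s)\|\tau_sg-\mu*g\|^2=\|g\|^2-\|\mu*g\|^2\le\eta.$$
Thus $\tau_{a_1}g$ and $\tau_{a_2}g$ are both within $\sqrt{\eta/\alpha}$ of $\mu*g$. It follows that $\|\tau_{a_1-a_2}g-g\|\le2\sqrt{\eta/\alpha}$, and hence
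$$\|\tau_sg-\mu*g\|\le2L\sqrt{\eta/\alpha}\qquad(s\in S).$$
Averaging over $S$ gives $\|(T-T_S)T^i\nu\|\le2L\sqrt{\eta/\alpha}$.

From the identity $T^k-T_S^k=\sum_{i<k}T_S^{k-1-i}(T-T_S)T^i$, we get
$$\sqrt{1-\eta}\le\tfrac12+2kL\sqrt{\eta/\alpha}.$$
This forces $\eta\ge\eta_0:=\alpha/(64k^2L^2)$. Hence $\|T^k\|\le e^{-\eta_0/2}$.

Let $\pi$ be any stationary law. Apply this bound to the difference between the point mass at $a$ and $\pi$, taking its even part in case (b). In case (b), the difference of the laws at time $n$ is the image under $K_\mu$ of the even part of their difference at time $n-1$. Since $K_\mu$ contracts $\ell^1$, in both cases
$$\|K_\mu^n(a,\cdot)-\pi\|_{TV}\le\sqrt{p/2}\,\|T^{n-1}\|\le\sqrt p\,\exp\Big(-\frac{\alpha n}{128k^3L^2}\Big).$$
This proves that $\pi$ is unique, and (13) gives the stated bound. ∎

### Proof of Corollary 3

Take $k=\lceil(1+\epsilon)t\rceil\ge2$ and $\Lambda=\lfloor|S|^{\epsilon/120}\rfloor$. Then $|S|\ge\Lambda^{60}p^{1/k}$. Since $k=o(\sqrt{\log p})$, the remaining hypothesis of Theorem 2 holds for large $p$.

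By (12), the stationary law $\pi$ is unique. Let $\pi_0$ be uniform. Then $\pi-\pi_0=\pi\mathcal E$, so
$$\|\pi-\pi_0\|\le\sqrt{14/\Lambda}\,\big(p^{-1/2}+\|\pi-\pi_0\|\big).$$
Hence $\|\pi-\pi_0\|_{TV}=o(1)$. By Cauchy–Schwarz and Theorem 2,
$$\frac1p\sum_a\|K_S^k(a,\cdot)-\pi_0\|_{TV}\le\tfrac12\sqrt{14/\Lambda}=o(1).$$
Markov's inequality gives the upper bound. For the lower bound, the law at time $\lfloor(1-\epsilon)t\rfloor$ is supported on at most $p^{1-\epsilon}$ points. ∎

### Proof of Corollary 4

Assume $A\ne\emptyset$, and put $B=|(A+1)\setminus A|+|f(A)\setminus A|\ge1$. Use the parameters (13). If $L\ge p$, the claim is immediate. Otherwise take $S=\{0,\dots,L-1\}$.

Every point has at most $2d$ preimages under $f$, including poles. So the columns of $K_S$ sum to at most $2d$, and at most $2dLB$ points of $A$ can leave $A$ in one step. Decomposing by the first exit time,
$$\sum_{a\in A,\ b\notin A}K_S^k(a,b)\le k(2d)^kLB.$$
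By (3) with $\mathcal A=A\times A$, the left side is at least $|A|/4$. Now use (13). ∎
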